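\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\sd}{\mathbin{\triangle}}

\title[Convergence of Arctic Boundaries]{Convergence of Arctic Boundaries in Periodic Dimer Models on Polygons}
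\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dimer model on a doubly periodic weighted bipartite planar graph, restricted to a polygon of size $N$. The variational principle locates the frozen facets of the limit shape, but it leaves room for $o(N)$ defect lines running across them. We prove that, under a matching condition on the heights of the corners, a compact part of such a facet contains no defect at all with probability at least $1-e^{-cN}$. Hence the non-frozen set converges in the Hausdorff distance. The result applies to lozenge and domino tilings of dilated simple polygons with periodic weights, includes quasi-frozen facets, and puts no restriction on the singularities of the arctic curve. The main tool holds in arbitrary simply connected domains: a group of $k$ defect lines can bulge beyond a straight line only by about $\sqrt{kN}$.
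\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a $\Z^2$-periodic bipartite planar graph with periodic edge weights $w>0$, and let $G_N$ be the part of $G$ lying in a large polygon $N\Omega$. The dimer model is the random perfect matching $M$ of $G_N$ with law
\begin{equation}\label{model}
\PP(M)\propto\prod_{e\in M}w(e).
\end{equation}
The square and the hexagonal lattice give random domino and lozenge tilings, respectively. A matching is encoded by its height function $h$. By the variational principle \cite{CKP,KOS,Ku}, $h/N$ approaches a deterministic limit shape $\varphi$.

The limit shape typically has \emph{frozen facets}, which are open sets where its slope is that of a rigid periodic matching $M_0$. For natural classes of polygons, these facets are separated from the disordered region by an algebraic \emph{arctic curve} \cite{KO,ADPZ}. The arctic circle theorem of Jockusch, Propp and Shor \cite{JPS} asserts more than the existence of facets. It says that, outside a slightly enlarged inscribed circle, \emph{every} domino in a typical tiling of the Aztec diamond follows the brickwork pattern.

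This stronger statement does not follow from the variational principle. The edges of $M\sd M_0$, which we call \emph{defects}, form the level lines of $h$. Convergence of $h/N$ shows only that $o(N)$ of these lines visit a facet, whereas the edge of the frozen region is the position of a single line. Stray lines can really occur: one notch in the boundary may create one without changing $\varphi$, which is the basis of the tangent method \cite{CS}.

Exact freezing has been obtained from explicit formulas for special domains, such as the Aztec diamond \cite{CEP} and the hexagon \cite{BKMM}. The most general result we know is due to Huang \cite{Hu} and Aggarwal and Huang \cite{AH}. They prove a nearly optimal concentration estimate and Airy fluctuations for \emph{uniform lozenge} tilings of simply connected polygons, provided that the limit shape avoids certain singular configurations, including tacnodes and cuspidal turning points. To our knowledge, the question has remained open for domino tilings of general polygons, even with uniform weights, and for periodically weighted models on general polygons. The purpose of this paper is to settle it for all these models by one argument. We describe the two main results below. Their exact formulations are Proposition \ref{P.cap} and Theorem \ref{T.main}.

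\subsection{The reach of a group of defect lines}
Fix a straight line in a direction along which defect lines can travel. A \emph{cap} is a component of the part of $\{h<\ell\}$ above this line that does not touch the boundary of the domain. Its \emph{depth} is the maximum of $\ell-h$ on it, and its \emph{reach} is how far it extends above the line. In any simply connected domain of size $N$, and for $r\geq\sqrt N\log^2N$, we show that with probability at least $1-e^{-cr^2/N}$ all caps satisfy
\begin{equation}\label{intro.cap}
\text{reach}\leq C\big(\sqrt{N\cdot\text{depth}}+r\big).
\end{equation}
In particular, $o(N)$ defect lines cannot push one another over a distance of order $N$.

To prove this, we compare a cap of depth $k$ with $k$ disjoint random paths, each confined to its own thin tube. Pushing half of the paths to a distance $d\gg\sqrt{kN}$ costs more than the confinement does. Hence the depth is halved within a distance of order $\sqrt{kN}$, and these distances are summable over dyadic $k$. Since the depth is an integer, the iteration terminates.

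\subsection{Convergence of the arctic boundaries}
Let $U$ be a frozen facet associated with $M_0$. Suppose that the corners of the polygon that lie on the plane of this facet in the limit also have equal heights on the lattice. We prove that, for every compact $K\subset U$ and all large $N$,
\begin{equation}\label{intro.main}
\PP\big(M\text{ coincides with }M_0\text{ on }NK\big)\geq1-e^{-cN}.
\end{equation}
The condition on the corners cannot be dropped, and it is automatic for dilations of a fixed lattice polygon. Thus \eqref{intro.main} holds for lozenge and domino tilings of such polygons with arbitrary periodic weights, in every facet whose slope is a vertex of the Newton polygon. For generic weights it also holds in the quasi-frozen facets, whose slopes are the other lattice points on the boundary of the Newton polygon. See Corollary \ref{C.tilings}.

The proof encloses a given point of $U$ in a region to which \eqref{intro.cap} applies.
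\begin{enumerate}[(1)]
\item Applying \eqref{intro.cap} upside down, we find that the lower edge of the facet is concave. A slightly raised tangent line serves as the base of the region.
\item The height is non-decreasing along certain vertical lattice rays. Such rays, together with arcs of the boundary, close the region from the sides and from above. The polygon need not be convex.
\item Any cap in the region has depth $o(N)$, so it cannot reach the given point.
\end{enumerate}
We use no formula for the limit shape and no regularity of the arctic curve. On the other hand, \eqref{intro.main} locates the boundary only up to $o(N)$, so it does not recover the fluctuation results of \cite{AH}. Gaseous facets are not considered.

\subsection{Other related works}
Detailed asymptotics are available for several other exactly solvable families, including trapezoids \cite{Pe}, doubly periodic Aztec diamonds \cite{BB} and astroidal zig-zag graphs \cite{BBG}. Aggarwal \cite{Ag} proved an arctic curve theorem for the ice model on three-bundle domains by justifying the tangent method. His proof uses monotone comparison of path ensembles, a technique also central to \cite{CH}. Our comparison is an instance of Sheffield's cluster swapping \cite{Sh}. Local convexity of arctic curves is known from \cite{KO,ADPZ}, but we prove the version that we need.

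The halving scheme is a discrete De Giorgi iteration. The underlying principle, that a solution which is small next to an empty region cannot invade it, is familiar from the porous medium equation \cite{CF}. See \cite{TZ} for its use in passing from convergence of solutions to convergence of supports.

\subsection{Organization of the paper}
Section \ref{S.prelim} contains the setting and some basic facts. Section \ref{S.walk} treats a single defect line, and Section \ref{S.cap} proves \eqref{intro.cap}. The geometric arguments are in Section \ref{S.geom}, and the main theorem is proved in Section \ref{S.main}. Appendix \ref{S.app} verifies the assumptions for lozenges and dominoes.

\section{Preliminaries}\label{S.prelim}

\subsection{Notations}
\begin{itemize}
\item $G$ is a connected, locally finite, bipartite graph embedded in $\R^2$, each face of which is bounded by a simple cycle. Translations by $\Z^2$ preserve $G$, its coloring and the weights, and $G/\Z^2$ is finite. ``Periodic'' means $\Z^2$-invariant. Faces are identified with the vertices of a periodically embedded dual graph.

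\item Fix a periodic perfect matching $M_0$. Direct the edges of $M_0$ from black to white and all other edges from white to black. Call this directed graph $D$, and let $\bar D:=D/\Z^2$. Set $\nu(e):=1/w(e)$ for $e\in M_0$ and $\nu(e):=w(e)$ otherwise. The weight of a set of edges is the product of their weights. The dual of an edge $e$ is directed from the face $e^-$ on its right to the face $e^+$ on its left.

\item A \emph{domain} is a simple cycle $\Gamma$ of the undirected dual graph such that the subgraph $G_\Gamma$ induced by the enclosed vertices has a perfect matching. Faces are \emph{inner}, \emph{boundary} or \emph{outer} according as they lie inside, on or outside $\Gamma$. The inner and boundary faces form the set $F_\Gamma$.

\item For a perfect matching $M$ of $G_\Gamma$, the height function $h:F_\Gamma\to\Z$ is defined by
\begin{equation}\label{height}
h(e^+)-h(e^-)=\mathbf 1\{e\in M\sd M_0\}
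\end{equation}
for all edges $e$ with an endpoint in $G_\Gamma$, and by $h=0$ at a fixed boundary face. Its boundary values do not depend on $M$. It is non-decreasing along directed dual edges in the domain.

\item For a periodic matching, \eqref{height} defines a function that is linear up to a bounded error. The convex hull of the resulting slopes is the \emph{Newton polygon} $\cN$. With this normalization, $M_0$ has slope $0$.

\item For $\lambda\in\R^2$, let $\rho(\lambda)$ be the spectral radius of the weighted adjacency matrix $A(\lambda)$ of $\bar D$ in which an edge $e$ from $u$ to $v$ has weight $\nu(e)e^{\lambda\cdot(v-u)}$.
\end{itemize}

\subsection{Assumptions}
We always assume that every edge of $G$ lies in a periodic perfect matching, that $\cN$ has non-empty interior, and that $M_0$ is frozen in the following sense.

\begin{definition}\label{D.frozen}
$M_0$ is \emph{frozen} if $D$ has no directed cycle and $\rho(\lambda)<1$ for some $\lambda\in\R^2$.
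\end{definition}

The first condition says that $M_0$ admits no finite modification. The second says that long defect lines are suppressed by a suitable magnetic field.

Let $\Omega$ be the interior of a simple polygon with vertices $v_1,\dots,v_n$. Let $\Gamma_N$ be domains, write $G_N$ and $F_N$ for the corresponding graphs and sets of faces, and let $M$ have the law \eqref{model}. We assume the following.
\begin{itemize}
\item[{\bf(H1)}] $\Gamma_N$ is divided into $n$ arcs by faces $v_{1,N},\dots,v_{n,N}$. After scaling by $1/N$, the $i$-th arc converges uniformly, as a parametrized curve, to the side $[v_i,v_{i+1}]$.
\item[{\bf(H2)}] $h$ is monotone along each arc, and the boundary values of $h/N$ converge uniformly to a function that is affine on each side.
\item[{\bf(H3)}] For each $z\in\partial\Omega$ there is $\delta>0$ such that, for all large $N$, some perfect matching of $G$ has no edge that meets the disc $B(Nz,\delta N)$ and crosses $\Gamma_N$.
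\end{itemize}
Let $\varphi$ be the limit shape (see Theorem \ref{T.shape}). A \emph{facet} is a component of the set of points of $\Omega$ near which $\varphi$ is constant. The value $\theta$ of $\varphi$ on it is its \emph{level}. The matching condition at the level $\theta$ reads as follows.
\begin{itemize}
\item[{\bf(H4)}] There are integers $\ell_N=\theta N+o(N)$ such that $h(v_{i,N})=\ell_N$ whenever $\varphi(v_i)=\theta$.
\end{itemize}

The main examples are the \emph{dilated polygons}. To define them, place the origin at a face and let the $v_i$ belong to the period lattice. For lozenges, the sides of $\Omega$ follow the dual triangular lattice and $\Gamma_N=N\partial\Omega$. For dominoes, the sides are diagonal, consecutive sides are perpendicular, and each side of $N\Omega$ is replaced by one of the two staircases joining its endpoints, the choice being independent of $N$. In both cases we require $\Gamma_N$ to be a domain. The next lemma is proved in Appendix \ref{S.app}.

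\begin{lemma}\label{L.ex}
\begin{enumerate}[(1)]
\item If the slope of a periodic matching is a vertex of $\cN$, and no other periodic matching has that slope, then it is frozen.
\item On the square and hexagonal lattices, every vertex of $\cN$ is the slope of a frozen matching. For generic periodic weights, so is every lattice point of $\partial\cN$.
\item Dilated polygons satisfy {\bf(H1)}--{\bf(H4)} for every $M_0$ and every $\theta$.
\end{enumerate}
\end{lemma}

\subsection{Preliminary results}
We use the following standard facts.

\begin{theorem}[\cite{CEP,CKP,Ku}]\label{T.shape}
Assume {\bf(H1)} and {\bf(H2)}. There is a function $\varphi\in C(\Ob)$, locally Lipschitz in $\Omega$ with $\nabla\varphi\in\cN$ almost everywhere, such that $\EE h(f_N)/N\to\varphi(z)$ whenever $f_N\in F_N$ and $f_N/N\to z$. Moreover, there is $c>0$ such that
\begin{equation}\label{conc}
\PP\big(|h(f)-\EE h(f)|\geq\eps N\big)\leq2e^{-c\eps^2N}\qquad\text{for all }f\in F_N,\ \eps>0.
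\end{equation}
\end{theorem}

Recall that \eqref{conc} is Azuma's inequality for the martingale obtained by revealing $h$ along a dual path of length $O(N)$ from the boundary to $f$. Its increments are at most $1$ by monotonicity in the boundary values.

If $M'$ is a periodic matching, then $M'\sd M_0$ projects to a disjoint union of directed cycles of $\bar D$. Conversely, flipping a simple directed cycle of $\bar D$ gives a periodic matching. Hence each edge outside $M_0$ lies on a directed cycle of $\bar D$. So does each edge of $M_0$, since a cycle through a vertex must use the $M_0$-edge there. Thus $\bar D$ is strongly connected. Let $\cC\subset\R^2$ be the cone generated by the homology classes of its directed cycles. A periodic matching with $[M'\sd M_0]=(a,b)$ has slope $(-b,a)$. Therefore $\cC$ is the cone generated by $\cN$, rotated by a right angle, and it has non-empty interior.

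\begin{lemma}\label{L.ray}
There is $\be\in\Z^2\setminus\{0\}$ with $\det(v,\be)\geq0$ for all $v\in\cC$ such that the following holds. Through every face $f$ there is a simple bi-infinite directed dual path whose forward and backward halves follow $f+\R_+\be$ and $f-\R_+\be$, respectively, with uniformly bounded error.
\end{lemma}

\begin{proof}
Since $D$ is acyclic, the cycles of $\bar D$ have non-zero classes. Hence every edge of $D$ lies on a directed path that tends to infinity in both directions. A simple directed dual cycle in the plane could be crossed by such a path in one direction only, so there is no such cycle. Also, no face of $D$ is bounded by a directed cycle, so every face has both incoming and outgoing dual edges. It follows that the dual graph on the torus has a directed cycle, and that its class $\be$ is non-zero.

All crossings of a directed cycle of $\bar D$ with a directed dual cycle are positive. Hence $\det(v,\be')\geq0$ for all $v\in\cC$, whenever $\be'$ is the class of a directed dual cycle. As $\cC$ has interior, $\be'$ is never a negative multiple of $\be$.

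Starting from $f$, follow dual edges until the projection to the torus closes a cycle, of class $\be'$ say. If $\be'$ is a positive multiple of $\be$, repeat this cycle forever. Otherwise it has non-zero intersection number with the cycle of class $\be$, so the two share a face, and we switch cycles there. The backward half is constructed in the same way.
\end{proof}

We call the forward half the \emph{ray} from $f$. From now on we use positively oriented linear coordinates $(t,y)$ in which $\be=(0,1)$. The words ``vertical'', ``above'' and ``below'' refer to them. Then $\cC\subset\{t\geq0\}$, and the set of \emph{admissible slopes}
\[
S:=\{s\in\R:\ (1,s)\in\operatorname{int}\cC\}=(s_-,s_+)
\]
is a non-empty open interval, possibly unbounded. Since $(\partial_y\varphi,-\partial_t\varphi)\in\cC$ almost everywhere, along segments in $\Omega$ we have
\begin{equation}\label{mono}
\begin{aligned}
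&\varphi\text{ is non-decreasing in the directions $(0,1)$ and $(1,s)$ with }s\geq s_+,\\
&\varphi\text{ is non-increasing in the directions $(1,s)$ with }s\leq s_-.
\end{aligned}
\end{equation}
By continuity, $\varphi$ is also non-decreasing along vertical segments in $\Ob$.

\section{Estimates for a Single Defect Line}\label{S.walk}

In this section and the next, we fix $s\in S$ and write $Y:=y-st$. The constants $c,C>0$ and the terms $O(1)$ depend only on $G$, $w$, $M_0$, the coordinates and $s$.

We first turn $\nu$ into a random walk with drift parallel to $(1,s)$. As $A(\lambda)$ is irreducible, $\log\rho$ is smooth, and it is convex by \cite{Ki}. A simple cycle of $\bar D$ with class $v$, weight $W$ and length $j$ satisfies $We^{\lambda\cdot v}\leq\rho(\lambda)^j$. Hence, for each $v\in\cC$, the function $\lambda\cdot v$ is bounded above on $\{\rho\leq1\}$. Because $(1,s)$ is interior to $\cC$, the superlevel sets of $\lambda\cdot(1,s)$ in $\{\rho\leq1\}$ are compact, so this function has a maximizer $\lambda$ there. At this point $\rho=1$, and $\nabla\log\rho\neq0$ since $\inf\rho<1$. Thus
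\[
\nabla\log\rho(\lambda)=\kappa(1,s)\qquad\text{for some }\kappa>0.
\]
Let $\psi>0$ be the right Perron vector of $A(\lambda)$, regarded as a periodic function. For an edge $e$ from $u$ to $v$, set
\begin{equation}\label{pi}
\pi(e):=\nu(e)\,e^{\lambda\cdot(v-u)}\,\psi(v)/\psi(u).
\end{equation}
These are the transition probabilities of a Markov chain $(X_j)$ on $D$, whose stationary mean increment is $\nabla\log\rho(\lambda)$. Solving the Poisson equation on $\bar D$ gives a periodic $\R^2$-valued function $\chi$ such that
\begin{equation}\label{mart}
X_j+\chi(X_j)-j\kappa(1,s)\quad\text{is a martingale with bounded increments.}
\end{equation}

\begin{lemma}\label{L.walk}
Let $N\geq C$, and start the chain at a vertex $a$.
\begin{enumerate}[(1)]
\item For $0\leq d\leq N$, the probability of visiting $\{Y\geq Y(a)+d,\ t\leq t(a)+5N\}$ is at most $Ce^{-cd^2/N}$.
\item For $C\leq m\leq N$, there is a vertex $b$ with $t(b)\geq t(a)+4N$ such that the directed paths from $a$ to $b$ with all vertices in $\{|Y-Y(a)|\leq m\}$ have total $\pi$-weight at least $N^{-2}e^{-CN/m^2}$.
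\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{mart} and Azuma's inequality, there is $j_0\leq CN$ such that
\begin{equation}\label{late}
\PP\big(t(X_j)\leq t(a)+5N\text{ for some }j\geq j_0\big)\leq e^{-N}.
\end{equation}
Also, $Z_j:=Y(X_j+\chi(X_j))-Y(a+\chi(a))$ is a martingale with bounded increments, and $Z_j=Y(X_j)-Y(a)+O(1)$. Part (1) follows from \eqref{late} and the maximal Azuma inequality for $(Z_j)_{j\leq j_0}$.

For (2), let $\Phi(z):=(1-4z^2/m^2)_+^2$. This function is $C^{1,1}$ with $|\Phi''|\leq C/m^2$. It is convex on each component of $\{|z|\geq m/\sqrt{12}\}$, and it is at least $1/4$ on $\{|z|\leq m/3\}$. Use Jensen's inequality if $|Z_j|>m/3$ and Taylor's formula otherwise. For large $m$, we obtain
\[
\EE[\Phi(Z_{j+1})\mid X_0,\dots,X_j]\geq(1-C/m^2)\,\Phi(Z_j).
\]
Let $E_j:=\{\max_{i\leq j}|Z_i|<m/2\}$. Then $\Phi(Z_{j+1})\mathbf 1_{E_{j+1}}=\Phi(Z_{j+1})\mathbf 1_{E_j}$. Hence, for large $m$ and $N$,
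\[
\PP(E_{j_0})\geq(1-C/m^2)^{j_0}\geq e^{-CN/m^2}\geq2e^{-N}.
\]
By \eqref{late}, with probability at least $\frac12e^{-CN/m^2}$ the chain enters $\{t\geq t(a)+4N\}$ without having left $\{|Y-Y(a)|\leq m\}$. There are at most $Cm$ possible entrance points, and we let $b$ be the most likely one.
\end{proof}

\section{Uniform Estimates for Caps}\label{S.cap}

In this section $N\geq C$ is an integer and $\Gamma$ is any domain with $F_\Gamma\subset\{|t|\leq N,\ |Y|\leq N\}$. The assumptions {\bf(H1)}--{\bf(H4)} are not used.

\begin{definition}
Let $\ell\in\Z$ and $\alpha\in[-N,N]$. An \emph{upper cap} with level $\ell$ and base $\alpha$ is a connected component $\cK$ of
\[
\{f\in F_\Gamma:\ h(f)<\ell,\ Y(f)>\alpha\}
\]
that contains no boundary face. A \emph{lower cap} is defined by reversing both inequalities. In either case, the \emph{depth} of $\cK$ is $\max_\cK|h-\ell|$ and its \emph{reach} is $\max_\cK|Y-\alpha|$.
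\end{definition}

The reflection $y\mapsto-y$ exchanges left and right, and so replaces $h$ by $-h$ and $S$ by $-S$. It preserves our assumptions and the conclusion of Lemma \ref{L.ray}, and it turns lower caps into upper caps. It therefore suffices to study upper caps. The next lemma shows that the depth is halved within a controlled distance.

\begin{lemma}\label{L.half}
There are $c,C_1>0$ with the following property. Let $k\geq1$ and $\ell$ be integers, let $|\alpha|\leq N$, and suppose that
\begin{equation}\label{d}
d\geq C_1\sqrt{N(k+\log N)}.
\end{equation}
Let $x\in F_\Gamma$ satisfy $Y(x)\geq\alpha+d$. Let $E$ be the event that $\ell-h(x)>k/2$ and that $x$ belongs to an upper cap with level $\ell$, base $\alpha$ and depth at most $k$. Then $\PP(E)\leq e^{-ckd^2/N}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the comparison paths.} Let $m:=\lfloor d/(8k)\rfloor$. Since $d\leq2N$, \eqref{d} gives $d/k\geq C_1^2/2$. So $m\leq N$, and $m$ is as large as we wish if $C_1$ is large. Choose a vertex $a$ with $t(a)=-2N+O(1)$ and $Y(a)=\alpha+2m+O(1)$. Take $b$ from Lemma \ref{L.walk}(2), and set
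\[
a_i:=a+3im\be,\qquad b_i:=b+3im\be,\qquad0\leq i<k.
\]
Let $\cP$ be the set of families of $k$ vertex-disjoint directed paths joining $\{a_i\}$ to $\{b_i\}$, with any pairing. We identify a family with its edge set $\eta$. By \eqref{pi}, $\pi(\eta)/\nu(\eta)$ is constant on $\cP$. Let $\cP_0$ consist of the families in which, for every $i$, the path from $a_i$ ends at $b_i$ and has its vertices in $\{|Y-Y(a_i)|\leq m\}$. These tubes are disjoint, so
\begin{equation}\label{P0}
\pi(\cP_0)\geq\big(N^{-2}e^{-CN/m^2}\big)^k.
\end{equation}

Take two dual paths from Lemma \ref{L.ray} within $O(1)$ of the lines $t=\pm3N/2$. Edges of $D$ cross them only from left to right, so each path of $\eta\in\cP$ crosses each of them exactly once. It thus divides the strip between them into an upper part, on its left, and a lower part. For a face $f$ in the strip, put
\[
\beta_\eta(f):=\ell-\#\{\text{paths of $\eta$ having $f$ in their lower part}\}.
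\]
Then $\ell-k\leq\beta_\eta\leq\ell$ and $\beta_\eta(e^+)-\beta_\eta(e^-)=\mathbf 1\{e\in\eta\}$. A path having $f\in F_\Gamma$ in its lower part meets the vertical half-line above $f$, and otherwise it meets the half-line below $f$. The tubes lie in $\{\alpha+m-O(1)\leq Y\leq\alpha+d/2\}$. Hence, for $\eta\in\cP_0$ and $f\in F_\Gamma$,
\begin{equation}\label{barrier}
\beta_\eta(x)=\ell,\qquad\text{and}\qquad\beta_\eta(f)=\ell-k\ \text{ if }Y(f)\leq\alpha+m/2.
\end{equation}

Let $\cP_1:=\{\eta\in\cP:\ \ell-\beta_\eta(x)>k/2\}$. In any family, the path from $a_i$ meets $\{b_j\}$ only at its last vertex. It is thus a trajectory of the chain stopped on hitting $\{b_j\}$, and the total $\pi$-weight of such paths is at most $1$. Since $Y(a_i)\leq\alpha+3d/8$, a path having $x$ in its lower part visits $\{Y\geq Y(a_i)+d/2,\ t\leq t(a_i)+5N\}$. We drop the disjointness constraint and sum over the set of indices of such paths. By Lemma \ref{L.walk}(1),
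\begin{equation}\label{P1}
\pi(\cP_1)\leq2^k\big(Ce^{-cd^2/N}\big)^{k/2}.
\end{equation}

\emph{Step 2: swapping a cluster.} Let $M\in E$, let $\cK$ be the cap containing $x$, and let $\eta\in\cP_0$. Write $\omega:=M\sd M_0$ and $\beta:=\beta_\eta$. Let $\Lambda$ be the component of $\{f\in F_\Gamma:\ h(f)<\beta(f)\}$ containing $x$. We claim that $\Lambda\subset\cK$. If $f\in\Lambda\cap\cK$, then $\beta(f)>h(f)\geq\ell-k$, so $Y(f)>\alpha+m/2$ by \eqref{barrier}. Any neighbor $f'\in\Lambda$ of $f$ then has $Y(f')>\alpha$ and $h(f')<\beta(f')\leq\ell$, so $f'\in\cK$. The claim follows. In particular, all faces of $\Lambda$ are inner.

Define $(\omega',\eta')$ by exchanging $\omega$ and $\eta$ on all edges that border a face of $\Lambda$. These edges belong to $G_\Gamma$. Consider a vertex $v$ of $G_\Gamma$. Each of $\omega$ and $\eta$ contains either no edge at $v$, or the $M_0$-edge and exactly one other edge. So $\omega\sd\eta$ has zero or two edges at $v$. In the second case, these edges split the faces around $v$ into two connected groups, on which $\beta-h$ takes two consecutive values. If some face around $v$ lies in $\Lambda$, then so does the whole group with the larger value, and both edges are exchanged. Otherwise neither is.

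Thus, at every vertex, the two configurations are either exchanged entirely or left unchanged. It follows that $\omega'=M'\sd M_0$ for a perfect matching $M'$ of $G_\Gamma$. Since $D$ is acyclic, it also follows that $\eta'\in\cP$. Moreover,
\[
w(M')\,\nu(\eta')=w(M)\,\nu(\eta).
\]

The function $\beta-h$ changes by at most $1$ across an edge, so it vanishes on the faces adjacent to $\Lambda$ and not in $\Lambda$. Hence the new functions $h'$ and $\beta_{\eta'}$ are obtained by exchanging $h$ and $\beta$ on $\Lambda$. This has two consequences. First, $\beta_{\eta'}(x)=h(x)$, so $\eta'\in\cP_1$. Second, $\Lambda$ is the component of $\{h'>\beta_{\eta'}\}$ containing $x$, so the map $(M,\eta)\mapsto(M',\eta')$ is injective.

\emph{Step 3: conclusion.} Summing the weights gives $\PP(E)\,\pi(\cP_0)\leq\pi(\cP_1)$. By \eqref{P0} and \eqref{P1},
\[
\PP(E)\leq\big(CN^2\exp(CN/m^2-cd^2/N)\big)^k.
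\]
By \eqref{d}, we have $N/m^2\leq CNk^2/d^2\leq Ck$ and $d^2/N\geq C_1^2(k+\log N)$. The lemma follows by taking $C_1$ large.
\end{proof}

We now iterate this estimate over dyadic depths.

\begin{proposition}\label{P.cap}
Let $r\geq\sqrt N\log^2N$. With probability at least $1-e^{-cr^2/N}$, for every $k\geq1$, every upper or lower cap of depth $k$ has reach at most $C(\sqrt{kN}+r)$.
\end{proposition}

\begin{proof}
Every reach is at most $2N$, so we may assume $k\leq N$. For integers $j\geq0$ with $2^j\leq2N$, set
\[
d_j:=\Big\lceil C_1\sqrt{N(2^j+\log N)}+2^{-j/2}r\Big\rceil.
\]
Consider the events of Lemma \ref{L.half} with $(k,d)=(2^j,d_j)$, for all such $j$, all integers $\alpha\in[-N,N]$, and all $x$ and $\ell$. For each $x$, the value $h(x)$ lies within $CN$ of a fixed boundary value, so only $O(N)$ values of $\ell$ are relevant. There are thus at most $N^5$ non-empty events, each of probability at most $e^{-cr^2/N}$. Since $r^2/N\geq\log^4N$, their union obeys the same bound with a smaller $c$.

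Suppose that none of them occurs. Let $\cK$ be an upper cap with level $\ell$, base $\alpha$ and depth $k$, and choose $J$ with $k\leq2^J<2k$. Put $\alpha_J:=\lceil\alpha\rceil$ and $\alpha_{j-1}:=\alpha_j+d_j$ for $0\leq j\leq J$. The components of $\cK\cap\{Y>\alpha_j\}$, if any, are caps with base $\alpha_j$. By downward induction,
\[
\ell-h\leq2^j\quad\text{on }\cK\cap\{Y>\alpha_j\},\qquad j=J,\dots,0,-1.
\]
As $\ell-h\geq1$ on $\cK$, the set $\cK\cap\{Y>\alpha_{-1}\}$ is empty. So the reach is at most $1+\sum_{j=0}^Jd_j\leq C(\sqrt{kN}+r)$.
\end{proof}

\section{Geometry near a Facet}\label{S.geom}

We return to the domains $\Gamma_N$, fix $\theta$, and assume {\bf(H1)}--{\bf(H4)}. The arguments of this section are deterministic, and concern sequences of the following kind.

\begin{definition}
A sequence of perfect matchings of $G_N$, indexed by an infinite set of $N$, is \emph{typical} if the following hold.
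\begin{itemize}
\item[{\bf(T1)}] $h(f_N)/N\to\varphi(z)$ whenever $f_N\in F_N$ and $f_N/N\to z$, also along subsequences.
\item[{\bf(T2)}] For each rational $s\in S$ there is $C_s$ such that all upper and lower caps for $Y=y-st$ whose base line $\{Y=\alpha\}$ meets $N\Ob$ satisfy, uniformly,
\[
\text{reach}\leq C_s\sqrt{N\cdot\text{depth}}+o(N).
\]
\end{itemize}
\end{definition}

\begin{lemma}\label{L.typical}
Let $E_N$ be events. Either there is $c>0$ such that $\PP(E_N)\leq e^{-cN}$ for all large $N$, or there is a typical sequence of matchings belonging to the events $E_N$.
\end{lemma}

\begin{proof}
Enumerate the rational points of $S$. For each of them, apply Proposition \ref{P.cap} with $N$ replaced by a sufficiently large fixed multiple of $N$. Let $T_{N,j}$ be the event that its conclusion holds with $r=N/j$ for the first $j$ slopes, and that $|h-\EE h|\leq N/j$ on $F_N$. Together with \eqref{conc}, the proposition gives $\PP(T_{N,j}^c)\leq e^{-c_jN}$ for large $N$. If the first alternative fails, we can choose $N_1<N_2<\cdots$ with $E_{N_j}\cap T_{N_j,j}\neq\varnothing$. Matchings picked from these sets form a typical sequence.
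\end{proof}

Fix a typical sequence for the rest of the section. All statements about it are meant for large $N$. By {\bf(H1)}, the faces in the dilation of a compact subset of $\Omega$ are inner, and those in the dilation of a compact subset of $\R^2\setminus\Ob$ are outer.

\subsection{Concavity of the lower edge}
For $p\in\Omega$, let $p_\downarrow$ be the first point of $\partial\Omega$ vertically below $p$. Define
\[
A:=\overline{\{\varphi<\theta\}},\qquad W:=\{p\in\Omega:\ \varphi(p_\downarrow)<\theta\}.
\]
By \eqref{mono}, $p\in W$ if and only if a closed vertical segment in $\Omega$ leads down from $p$ to a point with $\varphi<\theta$. Hence $W$ is open.

\begin{lemma}\label{L.chord}
Let $[p,p']\subset W\cap\{\varphi\leq\theta\}$ be a non-vertical segment with $p,p'\in A$. Then $\varphi<\theta$ on the open segment $(q_\downarrow,q)$ for every $q\in(p,p')$.
\end{lemma}

\begin{proof}
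Suppose that $\varphi(q_*)\geq\theta$ at a point $q_*=(t_*,y_*)$ of such a segment. Let $[p,p']$ be the graph of an affine function $L$ over $[t_1,t_2]$. Consider the points $(t,y)$ with $y<L(t)$ and $\varphi(t,y)<\theta$ that are joined to $(t,L(t))$ by a vertical segment in $\Omega$. They form an open set, whose vertical sections are non-empty intervals for all $t$ in a compact interval $J$ containing $[t_1,t_2]$ in its interior. A partition of unity gives a continuous function $g_0$ on $J$ with graph in this set. By \eqref{mono}, $g_0(t_*)<y_*$. Fix an affine function $L'$ with rational slope $s$ such that $L'<L$ on $J$ and $L'(t_*)>y_*$.

Let $\eps>0$. Choose points with $\varphi<\theta$ very close to $p$ and $p'$, and let $t_1'<t_*<t_2'$ be their abscissae. Put
\begin{align*}
R&:=\{(t,y):\ t_1'\leq t\leq t_2',\ g_0(t)\leq y\leq L'(t)\},\\
R_0&:=\{(t,y)\in R:\ t\in\{t_1',t_2'\}\text{ or }y=g_0(t)\}.
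\end{align*}
These are compact subsets of $\Omega$. By \eqref{mono} and continuity, $\varphi\leq\theta+\eps$ on $R$ and $\varphi<\theta$ on $R_0$. The line of slope $s$ through $q_*$ leaves $R$ through $R_0$ in both directions. So $\varphi$ is not monotone along it, and $s\in S$ by \eqref{mono}.

Choose $\eps'\in(0,\eps]$ with $\varphi<\theta-2\eps'$ on $R_0$. Consider the faces $f$ with $h(f)>\lfloor(\theta-\eps')N\rfloor$ for which $f/N$ lies strictly below the graph of $L'$, and take the component containing a face nearest to $Nq_*$. By {\bf(T1)}, this component keeps a distance of order $N$ from $NR_0$, so it stays in $NR$. It is therefore a lower cap of depth at most $3\eps N$. Now {\bf(T2)} gives $L'(t_*)-y_*\leq C_s\sqrt{3\eps}$. Since $L'$ does not depend on $\eps$, this is false for small $\eps$.
\end{proof}

\begin{corollary}\label{C.concave}
Suppose that the graph of an affine function $L$ over an open interval $J$ lies in $W\cap\{\varphi=\theta\}$. For $p=(t,L(t))$, let $(t,g(t))$ be the lowest point of $[p_\downarrow,p]$ at which $\varphi=\theta$. Then $g$ is concave on $J$, with slopes in $[s_-,s_+]$.
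\end{corollary}

\begin{proof}
The graph of $g$ lies in $A\cap W$. Near any abscissa in $J$, it lies in a thin trapezoid contained in $\Omega$, with top on the graph of $L$ and with $\varphi<\theta$ on the bottom. Any chord of $g$ in this trapezoid lies in $W\cap\{\varphi\leq\theta\}$. By Lemma \ref{L.chord}, $g$ lies weakly above the chord. So $g$ is locally concave, and hence concave. The bounds on its slopes follow from \eqref{mono}.
\end{proof}

\subsection{Shielding by the boundary}
Call a face \emph{low} if it belongs to $F_N$ and has $h<\ell_N$. All other faces, including the outer ones, are \emph{safe}. A dual path is called low or safe if all its faces are.

\begin{lemma}\label{L.bdry}
\begin{enumerate}[(1)]
\item If a side of $\Omega$ meets $\{\varphi\geq\theta\}$, the safe faces of the corresponding arc form a sub-arc, which converges after scaling to this intersection. If $\varphi\geq\theta$ on a neighborhood of $z$ in $\partial\Omega$, all boundary faces within $o(N)$ of $Nz$ are safe.
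\item Each low boundary face is joined by a low sub-arc of $\Gamma_N$ to some $v_{i,N}$ with $\varphi(v_i)<\theta$.
\item For each $z\in\Ob$ there is $\delta>0$ such that every directed dual path in $B(Nz,\delta N)$ starting at a safe face of $F_N$ is safe.
\end{enumerate}
\end{lemma}

\begin{proof}
By {\bf(H4)}, the face $v_{i,N}$ is safe if and only if $\varphi(v_i)\geq\theta$. The monotonicity in {\bf(H2)} gives (2). It also shows that the whole arc is safe when $\varphi\geq\theta$ at both ends of a side. If this inequality holds at just one end, the safe faces form a sub-arc containing that end, and $\varphi$ is strictly monotone on the side. This gives (1).

Part (3) is clear for $z\in\Omega$. For $z\in\partial\Omega$, combine $M$ inside $\Gamma_N$ with the matching from {\bf(H3)} outside. Every vertex in a disc of radius of order $N$ about $Nz$ is then covered exactly once. Hence \eqref{height} defines a function $\tilde h$ on all faces in half this disc, and $\tilde h$ is non-decreasing along directed dual edges. By {\bf(H1)}, if $\delta$ is small, any two faces of $F_N\cap B(Nz,\delta N)$ are connected through the domain within the half-size disc. So we may normalize $\tilde h$ to agree with $h$ on all these faces, and (3) follows.
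\end{proof}

We say that $p\in\Ob$ is \emph{shielded} if there are safe faces $f_N\in F_N$ with $f_N/N\to p$. This implies $\varphi(p)\geq\theta$. Points with $\varphi>\theta$ are shielded by {\bf(T1)}, and points of $\partial\Omega$ with $\varphi\geq\theta$ are shielded by Lemma \ref{L.bdry}(1).

For $p\in\Ob$, let $p^+$ be the top of the maximal vertical segment in $\Ob$ containing $p$, which may be a single point. Fix a point $\hat p$ vertically above $p^+$, depending only on $p^+$, such that $(p^+,\hat p]$ does not meet $\Ob$.

\begin{lemma}\label{L.wall}
Let $p$ be shielded by the faces $f_N$. Then there is a safe dual path that starts at $f_N$, stays within $o(N)$ of $N[p,\hat p]$, and ends within $o(N)$ of $N\hat p$. In particular, every point of $[p,p^+]\cap\Omega$ is shielded.
\end{lemma}

\begin{proof}
We have $\varphi\geq\theta$ on $[p,p^+]$. Divide this segment by points $p=z_0,\dots,z_j=p^+$ so that each open piece lies in $\Omega$ or in a side. Suppose that the path has been constructed up to a safe face of $F_N$ within $o(N)$ of $Nz_i$. Follow the ray from this face for a small distance of order $N$, arriving at a face $f$. This portion is safe by Lemma \ref{L.bdry}(3). There are three cases.

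If $i=j$, then $f$ is outer, and we continue to $N\hat p$ through outer faces.

If $(z_i,z_{i+1})\subset\Omega$, then $f$ is inner, so $h(f)\geq\ell_N$. Continue along the ray until it meets a boundary face or reaches the ordinate of $Nz_{i+1}$. The height does not decrease on the way, and we end at a safe face of $F_N$ within $o(N)$ of $Nz_{i+1}$.

Suppose finally that $(z_i,z_{i+1})$ lies in a side. If $f$ is inner, continue along the ray as before. If $f$ is outer, move through outer faces to a boundary face at distance $o(N)$, which is safe by Lemma \ref{L.bdry}(1). If $f$ is a boundary face, stay there. In each case we are at a safe face of $F_N$ that is either within $o(N)$ of $Nz_{i+1}$ or on the arc corresponding to this side. In the latter situation, follow the safe sub-arc from Lemma \ref{L.bdry}(1) to within $o(N)$ of $Nz_{i+1}$.

Induction on $i$ gives the path. It passes within $o(N)$ of every point of $N[p,p^+]$, which proves the last assertion.
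\end{proof}

The next lemma turns information at two points into an exact bound on an open set.

\begin{lemma}\label{L.enclose}
Let $I=[p_-,p_+]$ be a segment with rational slope $s\in S$, with $(p_-,p_+)\subset\Omega$ and $\varphi\geq\theta$ on $I$. Assume that both endpoints are shielded. If an endpoint lies on $\partial\Omega$, assume also that $\varphi\geq\theta$ on a neighborhood of it in $\partial\Omega$. Let $x$ lie strictly above a point of $(p_-,p_+)$ and be joined to it by a closed vertical segment in $\Omega$. Then there is $\delta>0$ such that $h\geq\ell_N$ on $B(Nx,\delta N)$.
\end{lemma}

\begin{proof}
Let $R$ be the set of points reached from $I$ by upward vertical segments in $\Ob$. It is compact, and $\varphi\geq\theta$ on $R$.

We first construct a contour. Partition $I$ by points $p_-=q_0,\dots,q_j=p_+$, from left to right, so that no vertex of $\Omega$ has abscissa strictly between those of two consecutive points. As $q$ runs over $(q_{i-1},q_i)$, the first boundary point above $q$ runs along a single side. Let $\sigma_i\subset R\cap\partial\Omega$ be the closure of the segment it describes. The endpoints of $\sigma_i$ lie on $[q_{i-1},q_{i-1}^+]$ and $[q_i,q_i^+]$.

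Let $\Sigma$ be the following closed curve. It runs along $I$ from $p_-$ to $p_+$, and then up to $\hat q_j$. For $i=j,\dots,1$, it goes down from $\hat q_i$ to the right end of $\sigma_i$, along $\sigma_i$, and up to $\hat q_{i-1}$. Finally it goes down from $\hat q_0$ to $p_-$. We have $\Sigma\cap\Ob\subset R$ and $x\notin\Sigma$. Counting crossings with a generic vertical half-line shows that $\Sigma$ has winding number $1$ near $x$, and winding number $0$ outside $R\cup\Sigma$.

We now copy $\Sigma$ on the lattice. Replace each $\sigma_i$ by a safe sub-arc from Lemma \ref{L.bdry}(1). From the ends of these sub-arcs, and from the faces shielding $p_\pm$, draw the paths of Lemma \ref{L.wall}. Join the two paths ending near each $N\hat q_i$ through outer faces. Close the walk by any dual path within $o(N)$ of $NI$, which we call its \emph{bottom}. We obtain a closed dual walk $\Sigma_N$ that is safe off its bottom. Each piece of $\Sigma_N/N$ lies within $o(1)$ of the corresponding segment of $\Sigma$, and has nearly the same endpoints. So the two curves have the same winding numbers outside an $o(1)$-neighborhood of $\Sigma$.

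Let $Y=y-st$, and let $\alpha$ be its value on $I$. Choose $\eps,\delta>0$ such that the closed disc $\overline{B}(x,\delta)$ lies in $\Omega\setminus\Sigma$ and in $\{Y>\alpha+2\eps\}$. Suppose that $B(Nx,\delta N)$ contains a low face for infinitely many $N$. Let $\cK$ be its component among the low faces with $Y>(\alpha+\eps)N$. Then $\cK$ shares no face with $\Sigma_N$. By planarity, $\Sigma_N$ has winding number $1$ on $\cK$. Hence all limit points of $\cK/N$ lie in $(R\cup\Sigma)\cap\Ob=R$. By {\bf(T1)},
\begin{equation}\label{shallow}
\max_\cK(\ell_N-h)=o(N).
\end{equation}

Next, $\cK$ contains no boundary face. Otherwise Lemma \ref{L.bdry}(2) gives a low sub-arc from that face to some $v_{i,N}$ with $\varphi(v_i)<\theta$. As $v_i\notin R\cup\Sigma$, the winding number at $v_{i,N}$ is $0$. So the sub-arc meets $\Sigma_N$, necessarily on its bottom. A boundary face on the bottom is within $o(N)$ of the dilation of an endpoint of $I$ lying on $\partial\Omega$. Such a face is safe by Lemma \ref{L.bdry}(1), a contradiction.

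Thus $\cK$ is an upper cap with reach at least $\eps N$. In view of \eqref{shallow}, this contradicts {\bf(T2)}.
\end{proof}

\section{Convergence of the Arctic Boundaries}\label{S.main}

\begin{theorem}\label{T.main}
Let $M_0$ be frozen, and assume {\bf(H1)}--{\bf(H3)}. Let $U$ be a facet whose level $\theta$ satisfies {\bf(H4)}. Then for every compact $K\subset U$ there is $c>0$ such that, for all large $N$, the following holds with probability at least $1-e^{-cN}$: we have $h=\ell_N$ on all faces in $NK$, and $M$ coincides with $M_0$ on all edges meeting $NK$.
\end{theorem}

\begin{proof}
By \eqref{height}, the assertion about edges follows from the one about faces for a slightly larger $K$. By Lemma \ref{L.typical}, it suffices to show that every typical sequence has $h=\ell_N$ on $NK$ for large $N$. By reflection, we need only prove $h\geq\ell_N$.

It is enough to show that every point of $U$ is shielded. Indeed, given $x\in U$, we can then apply Lemma \ref{L.enclose} to a short segment in $U$ passing just below $x$. Finitely many of the resulting discs cover $K$.

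So let $x=(t_0,y_0)\in U$. If $x\notin W$, then $x_\downarrow$ is shielded, and so is $x$ by Lemma \ref{L.wall}. Assume now that $x\in W$. Corollary \ref{C.concave}, applied to a short horizontal segment through $x$, gives a concave function $g$ near $t_0$. We have $g(t_0)<y_0$ since $U$ is open. Let $L_0$ be an affine function supporting $g$ at $t_0$. Its slope lies in the closure of $S$. We can therefore choose an affine function $L$, with rational slope in $S$, such that
\begin{enumerate}[(a)]
\item $L>L_0$ on the projection of $\Ob$ to the $t$-axis, and $L(t_0)<y_0$;
\item the graph of $L$ avoids the vertices of $\Omega$, and also the finitely many points where $\varphi=\theta$ on sides along which $\varphi$ is not constant.
\end{enumerate}
Near $t_0$, the graph of $L$ lies between that of $g$ and the line $y=y_0$, and hence in $W\cap\{\varphi=\theta\}$. Let $(t_-,t_+)$ be the maximal open interval containing $t_0$ over which the graph lies in $W\cap\{\varphi=\theta\}$. Corollary \ref{C.concave}, now applied to $L$, gives a concave function on this interval that agrees with $g$ near $t_0$. Calling it $g$ again, we have
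\begin{equation}\label{order}
g\leq L_0<L\qquad\text{on }(t_-,t_+).
\end{equation}

Let $p:=(t_+,L(t_+))$, so that $\varphi(p)=\theta$. We choose the endpoint $p_+$ according to three cases.

\emph{Case 1: $p\in\partial\Omega$.} By (b), $p$ is interior to a side on which $\varphi\equiv\theta$. It is shielded, and we take $p_+:=p$.

\emph{Case 2: $p\in\Omega\setminus W$.} Then $p_\downarrow$ is shielded, and so is $p$ by Lemma \ref{L.wall}. We again take $p_+:=p$.

\emph{Case 3: $p\in W$.} Consider the segment from $(t_0,g(t_0))\in A$ to $p$. Over $(t_0,t_+)$ it lies strictly between the graphs of $L_0$ and $L$. By \eqref{order}, it lies in $W\cap\{\varphi=\theta\}$, and its interior lies strictly above the graph of $g$. Lemma \ref{L.chord} now shows that $p\notin A$, so $\varphi\geq\theta$ near $p$. Since $W$ is open and $t_+$ is maximal, the graph of $L$ has points with $\varphi>\theta$ arbitrarily close to $p$ on its right. Take such a point $p_+$ with $[p,p_+]\subset\Omega\cap\{\varphi\geq\theta\}$. It is shielded.

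Choose $p_-$ in the same way. Then Lemma \ref{L.enclose} applies to $[p_-,p_+]$ and $x$, so $x$ is shielded.
\end{proof}

\begin{corollary}\label{C.haus}
Let $M_0$ be frozen. Assume {\bf(H1)}--{\bf(H3)}, and {\bf(H4)} at the level of every facet. Let $\mathcal U$ be the union of the facets, and let $\mathcal D_N$ be the union of the edges of $G_N$ that belong to $M\sd M_0$. For every $\eps>0$ there is $c>0$ such that, for all large $N$,
\[
\PP\Big(d_H\big(N^{-1}\mathcal D_N\cup\partial\Omega,\ \Ob\setminus\mathcal U\big)>\eps\Big)\leq e^{-cN},
\]
where $d_H$ denotes the Hausdorff distance.
\end{corollary}

\begin{proof}
The points of $\Ob$ at distance at least $\eps/2$ from $\Ob\setminus\mathcal U$ form a compact set, which meets finitely many facets. By Theorem \ref{T.main}, its dilation contains no defect, except with exponentially small probability. With {\bf(H1)}, this gives one of the two required inclusions.

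For the other, cover $\Omega\setminus\mathcal U$ by finitely many discs of radius $\eps/2$ centered in this set. Each of them contains a concentric disc, with closure in $\Omega$, on which $\varphi$ is not constant. By Theorem \ref{T.shape}, $h$ is non-constant on the dilations of all these smaller discs, except with exponentially small probability. Each of them then lies within $O(1)$ of a defect.
\end{proof}

Together with Lemma \ref{L.ex}, these results give the following.

\begin{corollary}\label{C.tilings}
For lozenge or domino tilings of dilated polygons with arbitrary periodic weights, the conclusions of Theorem \ref{T.main} and Corollary \ref{C.haus} hold for each of the three, respectively four, periodic tilings by tiles of a single type. For generic periodic weights, they also hold for a frozen tiling at each of the other lattice points of $\partial\cN$.
\end{corollary}

\begin{remark}
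The assumption {\bf(H4)} cannot be removed. Hexagons with sides $N,N,1,N,N,1$ satisfy {\bf(H1)}--{\bf(H3)} and converge to a rhombus, which is a single facet. Their uniform tilings are described by one random lattice path, which crosses the rhombus close to a diagonal.

The order $N$ of the exponent cannot be improved in general. In the regular hexagon of side $N$, pushing the outermost defect line onto the boundary is at most $4^N$-to-one, and the same holds for raising it to the upper envelope of itself and any fixed path. So a defect visits any given disc in the facet with probability at least $4^{-N}$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{L.ex}}\label{S.app}

We use two elementary facts. Every closed walk in $\bar D$ decomposes into simple cycles. The non-leading coefficients of the characteristic polynomial of $A(\lambda)$ are signed sums of products of the weights of disjoint simple cycles.

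(1) Take the given matching as $M_0$. Flipping a simple cycle of $\bar D$ gives another periodic matching. By the assumption, the classes $v$ of the simple cycles are non-zero and lie in a pointed cone. Choose $\lambda_0$ with $\lambda_0\cdot v<0$ for all of them. Then no closed walk has class zero, so $D$ is acyclic. Moreover, $\rho(T\lambda_0)\to0$ as $T\to\infty$.

(2) Classify the edges by their direction from white to black. There are three types on the hexagonal lattice and four on the square lattice. A vertex of $\cN$ is attained only by the matching that consists of all edges of one type, so (1) applies.

The matchings with slope on a given side of $\cN$ are those using only the two types at its ends. On the torus, the edges of these types form disjoint parallel zig-zag cycles $Z_1,\dots,Z_q$. Let $\mu_i$ be the weight of the edges of the first type in $Z_i$ divided by the weight of those of the second type. For generic weights these ratios are distinct, say $\mu_1>\dots>\mu_q$. For $0<j<q$, let $M_0$ use the first type on $Z_1,\dots,Z_j$ and the second type on the other cycles. These matchings realize all lattice points interior to the side.

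In $\bar D$, the cycles $Z_i$ with $i\leq j$ have a common class $\zeta$ and weights $\mu_i^{-1}$, and the others have class $-\zeta$ and weights $\mu_i$. All remaining simple cycles have classes strictly on one side of $\R\zeta$. A closed walk of class zero could therefore use only the $Z_i$. As these are disjoint, it would repeat a single one, which is impossible. So $D$ is acyclic.

Choose $\lambda_1$ with $\mu_{j+1}<e^{\lambda_1\cdot\zeta}<\mu_j$, so that every $Z_i$ has weight $W_i<1$ in $A(\lambda_1)$. Choose $\lambda_0$ orthogonal to $\zeta$ and negative on the remaining classes. As $T\to\infty$, the characteristic polynomial of $A(\lambda_1+T\lambda_0)$ tends to $\prod_i(X^{|Z_i|}-W_i)$. Hence $\rho(\lambda_1+T\lambda_0)<1$ for large $T$.

(3) Condition {\bf(H1)} is clear, with $v_{i,N}=Nv_i$. The edges crossing a given arc have inner endpoints of one color. Those in $M_0$ thus all point inwards or all point outwards, so $h$ is monotone along the arc. The arc consists of $N$ translates of a fixed path by periods. Normalizing $h(Nv_1)=0$, we see that $h(Nv_i)/N$ does not depend on $N$, and that $h$ is affine along each arc up to $O(1)$. This gives {\bf(H2)} and {\bf(H4)}.

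Finally, two consecutive arcs cross at most two of the three edge types on the hexagonal lattice, and three of the four types on the square lattice. The edges of a remaining type form a perfect matching as required in {\bf(H3)}. \qed

\end{document}
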